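\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thrm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Aut}{\mathrm{Aut}\,}
\newcommand{\IA}{\mathrm{IA}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\fa}{\mathfrak{a}}

\begin{document}
\title[The automorphism group of a free solvable group]
{The automorphism group of a free solvable group of rank and derived length at least three is not finitely generated}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the automorphism group of the free solvable group of rank $n \geq 3$ and derived length $d \geq 3$ is not finitely generated. This answers Mal'cev's finite generation question in all the remaining cases. The obstruction is a trace of the Jacobian matrix, taken on finite abelian covers.
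\end{abstract}
\maketitle

\section{Introduction}\label{S-Int}

Let $F=F_n$ be the free group of rank $n$, and $F^{(d)}$ its $d$-th derived subgroup. The quotient $S_{n,d}:=F/F^{(d)}$ is the free solvable group of rank $n$ and derived length $d$. An automorphism of $S_{n,d}$ is called tame if it comes from $\Aut F$. By Nielsen's theorem, the tame automorphisms form a finitely generated group. A problem of Mal'cev asks for a description of the whole group $\Aut S_{n,d}$, and in particular whether it is finitely generated. (See \cite[Problem (S1)]{BMS}.) In this paper we answer the latter question.

\vspace{0.5em}

The answer is classical if the rank or the derived length is at most two. We have $\Aut S_{n,1}=\GL(n,\Z)$. Bachmuth, Formanek and Mochizuki \cite{BFM} proved that every automorphism of $S_{2,d}$ is tame. In the metabelian case, Bachmuth and Mochizuki proved that $\Aut S_{3,2}$ is not finitely generated \cite{BM1}, whereas every automorphism of $S_{n,2}$ is tame for $n \geq 4$ \cite{BM2}. The last result was also obtained by Roman'kov.

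\vspace{0.5em}

For $n, d \geq 3$, Gupta and Levin \cite{GL} and Shpilrain \cite{Shp} found automorphisms of $S_{n,d}$ which are not tame, and Shpilrain showed that some automorphisms do not lift to $S_{n,d+1}$. To our knowledge, finite generation has not been decided for any pair $n,d \geq 3$. We show that the metabelian theorem for large rank has no analogue here.

\begin{thrm}[$=$ Theorem \ref{T-class}]\label{I-1}
For $n \geq 3$ and $d \geq 3$, the group $\Aut S_{n,d}$ is not finitely generated. Hence $\Aut S_{n,d}$ is finitely generated if and only if $n \leq 2$, or $d=1$, or $d=2$ and $n \geq 4$.
\end{thrm}

This is a special case of a result on product varieties. We write $\gamma_c$ for the $c$-th term of the lower central series.

\begin{thrm}[$=$ Theorem \ref{T-main}]\label{I-2}
Let $n \geq 3$, and let $R \neq 1$ be a fully invariant subgroup of $F$ contained in $F'$. Assume that $c \geq 3$, or that $c=2$ and $R \subset F''$. Then $\Aut (F/\gamma_c(R))$ is not finitely generated.
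\end{thrm}

For free solvable groups we obtain more.

\begin{thrm}[$=$ Theorem \ref{T-ab} and Corollary \ref{C-csp}]\label{I-3}
Let $n \geq 3$ and $d \geq 3$.
\begin{enumerate}
\item The abelianization of the IA-automorphism group of $S_{n,d}$ has infinite rank.
\item For each prime $p$, some subgroup of finite index in $\Aut S_{n,d}$ maps onto an infinite direct sum of copies of $\Z/p\Z$. In particular, $\Aut S_{n,d}$ does not have the congruence subgroup property.
\item The image of $\Aut S_{n,d+1}$ together with a finite set never generates $\Aut S_{n,d}$.
\end{enumerate}
\end{thrm}

Our argument resembles Satoh's proof \cite{Sat} that the kernel of the Magnus representation of $\Aut F$ has an abelianization of infinite rank. He passes to cyclic covers of the rose, applies the Johnson homomorphism of the cover, and tests it on automorphisms whose defining words contain a power $x_1^k$. Larger covers distinguish more exponents $k$. (Church and Farb \cite{ChF} work on the universal abelian cover for a similar purpose.) We use his cyclic covers for Theorem \ref{I-3} (1), which parallels his result. Our invariant is a trace of the Jacobian matrix in place of the Johnson homomorphism. Traces modulo commutators were used as an obstruction to tameness by Bryant, Gupta, Levin and Mochizuki \cite{BGLM}. The logarithmic form which we use is a standard specialization of the Dennis trace on $K_1$. Our test automorphisms move a single generator, like those of Chein \cite{Che} and of \cite{GL, Shp}.

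\vspace{0.5em}

The new point is the following. The Jacobian matrix of an automorphism of $S_{n,d}$ is defined over a square-zero extension of $\Z[S_{n,d-1}]$ which is still graded by $F/F'$. Its trace on the mod $q$ homology cover is a crossed homomorphism on the whole automorphism group. This crossed homomorphism is non-zero for every $q$, but it vanishes on any given automorphism once $q$ is large.

\vspace{0.5em}

In Section \ref{S-Pre}, we recall the Fox calculus and define the logarithmic trace. In Section \ref{S-Cov}, we construct the crossed homomorphisms. In Section \ref{S-Low}, we prove Theorem \ref{I-2}, using only elementary facts on free groups. In Section \ref{S-Ab}, we prove Theorem \ref{I-3}, for which we also need the vanishing of the Whitehead group of a torsion-free solvable group. In Section \ref{S-Cla}, we add the known cases and obtain Theorem \ref{I-1}.

\tableofcontents

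\section{Preliminaries}\label{S-Pre}

\subsection{Notation and conventions}

We fix a basis $x_1, \ldots, x_n$ of $F$.
\begin{itemize}
\item We set $[x,y]:=xyx^{-1}y^{-1}$. For a group $G$, we set $\gamma_1(G):=G$, $\gamma_{l+1}(G):=[\gamma_l(G),G]$ and $G':=\gamma_2(G)$.
\item Automorphisms act on the left. The group $\IA(G)$ consists of the automorphisms of $G$ which act trivially on $G/G'$.
\item The group $H:=F/F'$ is written additively, and $\bar{g} \in H$ is the class of $g \in F$. The image of $g$ in any other quotient is again written $g$.
\item For a normal subgroup $N$ of $F$, the kernel of $\Z[F] \to \Z[F/N]$ is denoted by $I(N)$. It is additively spanned by the elements $(u-1)g$ with $u \in N$ and $g \in F$.
\item A crossed homomorphism from $G$ to a $G$-module is a map $\delta$ satisfying $\delta(\alpha\beta)=\delta(\alpha)+\alpha\delta(\beta)$. Its zero set is a subgroup of $G$.
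\end{itemize}

We use the following facts on a free group $E$ of finite rank. (See \cite[Chapter 5]{MKS}.) The intersection of the $\gamma_l(E)$ is trivial. The sum $\bigoplus_l \gamma_l(E)/\gamma_{l+1}(E)$ is the free Lie ring on $E/E'$. It is additively free, and the bracket with a free generator is injective in each degree $l \geq 2$. We also use that finitely generated nilpotent groups are residually finite.

\subsection{Fox calculus}

The Fox derivatives $\partial_i : F \to \Z[F]$ are determined by $\partial_i x_j=\delta_{ij}$ and $\partial_i(fg)=\partial_i f+f\partial_i g$. For $g,u,v \in F$ and an endomorphism $\varphi$ of $F$, they satisfy
\begin{gather}
 g-1=\sum_{i=1}^n (\partial_i g)(x_i-1), \label{eq-fund} \\
 \partial_j(\varphi(g))=\sum_{i=1}^n \varphi(\partial_i g)\,\partial_j(\varphi(x_i)), \label{eq-chain} \\
 \partial_i[u,v]=(1-uvu^{-1})\,\partial_i u+(u-[u,v])\,\partial_i v. \label{eq-comm}
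\end{gather}
(See \cite{Fox}.) By (\ref{eq-comm}), we have $\partial_i(N') \subset I(N)$ for every normal subgroup $N$. Hence $\partial=(\partial_1,\ldots,\partial_n)$ induces a crossed homomorphism $F/N' \to \Z[F/N]^n$. By Magnus' embedding theorem \cite{Mag}, it is injective on $N/N'$.

\subsection{The logarithmic trace}\label{Ss-log}

Let $\Lambda=\bigoplus_{h \in H}\Lambda_h$ be a ring graded by $H$, and let $[\Lambda,\Lambda]$ be the additive span of the elements $\lambda\mu-\mu\lambda$. Set
\[ C(\Lambda):=\Lambda/[\Lambda,\Lambda], \hspace{2em} T(\Lambda):=C(\Lambda) \otimes_{\Z} H. \]
The group $C(\Lambda)$ inherits the grading, and we grade $T(\Lambda)$ by its first factor. The component of degree $h$ of an element $t$ is written $t_h$.

Define $D : \Lambda \to \Lambda \otimes H$ by $D\lambda:=\lambda \otimes h$ for $\lambda \in \Lambda_h$. This is a derivation, where $\Lambda$ acts on both sides of $\Lambda \otimes H$ through the first factor. We apply $D$ to matrices entry by entry, and set
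\[ \ell(A):=\tr(A^{-1}DA) \in T(\Lambda) \]
for an invertible matrix $A$ over $\Lambda$. We have
\[ (AB)^{-1}D(AB)=B^{-1}(A^{-1}DA)B+B^{-1}DB, \]
and the trace modulo commutators is invariant under conjugation. Therefore
\begin{equation}\label{eq-add}
 \ell(AB)=\ell(A)+\ell(B).
\end{equation}

\section{Traces of the Jacobian matrix on finite covers}\label{S-Cov}

In this section and the next, $n$, $R$ and $c$ are as in Theorem \ref{I-2}, and $S:=F/\gamma_c(R)$.

\subsection{A lift of the Magnus representation}

Set
\[ \fa:=I(R)I(F')+I([R,F]), \hspace{2em} \Lambda:=\Z[F]/\fa. \]
The two-sided ideal $\fa$ is additively spanned by the elements
\begin{equation}\label{eq-span}
 (s-1)(u-1)g \quad \text{and} \quad (w-1)g,
\end{equation}
where $s \in R$, $u \in F'$, $w \in [R,F]$ and $g \in F$. We grade $\Z[F]$ by giving $g$ the degree $\bar{g}$. Since $R \subset F'$, the elements (\ref{eq-span}) are homogeneous, so that $\Lambda$ is graded by $H$. For the same reason, $I(R)^2 \subset \fa$. We write $C:=C(\Lambda)$ and $T:=T(\Lambda)$.

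\begin{lem}\label{L-fox}
For $g \in \gamma_c(R)$, we have $\partial_i g \in \fa$ for all $i$, and $g-1 \in \fa$.
\end{lem}
\begin{proof}
The second assertion follows from the first by (\ref{eq-fund}). The elements whose Fox derivatives lie in $\fa$ form a subgroup of $F$, so it suffices to check generators.

Suppose $c \geq 3$. Then $\gamma_c(R)$ lies in the subgroup generated by the $[u,v]$ with $u \in R'$ and $v \in R$. Since $\partial_i u \in I(R)$, the first term of (\ref{eq-comm}) lies in $I(R)^2$. Since $u$ and $[u,v]$ belong to $[R,F]$, the second term lies in $I([R,F])$.

Suppose $c=2$ and $R \subset F''$. For $u,v \in R$, the derivatives $\partial_i u$ and $\partial_i v$ lie in $I(F')$. Hence both terms of (\ref{eq-comm}) lie in $I(R)I(F')$.
\end{proof}

Thus $\Lambda$ is a quotient of $\Z[S]$, and each $\partial_i$ induces a map $S \to \Lambda$. Any $\alpha \in \Aut S$ lifts to an endomorphism of $F$, which preserves $\fa$ because $R$ and $F'$ are fully invariant. It follows that the action of $\Aut S$ on $\Z[S]$ descends to $\Lambda$. The group $\Aut S$ also acts on $H=S/S'$, and we have $\alpha(\Lambda_h)=\Lambda_{\alpha(h)}$. For the diagonal action on $T$, this gives
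\begin{equation}\label{eq-nat}
 \alpha(T_h)=T_{\alpha(h)}, \hspace{2em} \ell(\alpha(A))=\alpha(\ell(A)).
\end{equation}

Let $J(\alpha)$ be the matrix over $\Lambda$ whose $(i,j)$-entry is $\partial_j(\alpha(x_i))$. Its reduction to $\Z[F/R]$ is the usual Magnus representation. By (\ref{eq-chain}),
\[ J(\alpha\beta)=\alpha(J(\beta))\,J(\alpha). \]
Applying this to $\alpha\alpha^{-1}$ and to $\alpha^{-1}\alpha$, we find that $\alpha(J(\alpha^{-1}))$ is a two-sided inverse of $J(\alpha)$. From (\ref{eq-add}) and (\ref{eq-nat}), we obtain

\begin{pro}\label{P-delta}
The map $\delta : \Aut S \to T$ defined by $\delta(\alpha):=\ell(J(\alpha))$ is a crossed homomorphism.
\end{pro}

\subsection{Passage to finite abelian covers}

Let $W$ be a subgroup of finite index in $F$ containing $F'$. We set
\[ \delta_W(\alpha):=\sum_{0 \neq h \in W/F'} \delta(\alpha)_h. \]
By (\ref{eq-nat}), this is a crossed homomorphism on the stabilizer of $W/F'$ in $\Aut S$.

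Let us explain how $\delta_W$ arises from the cover of the rose associated with $W$. Choose a transversal $t_1,\ldots,t_e$ of $W$ in $F$. It is a basis of $\Lambda$ as a left module over the subring $\Lambda_W:=\bigoplus_{h \in W/F'}\Lambda_h$. Right multiplication by $A \in \GL(n,\Lambda)$ on $\Lambda^n$ is therefore given by a matrix $A_W \in \GL(ne,\Lambda_W)$. For $\alpha \in \IA(S)$, the matrix $J(\alpha)_W$ is the Jacobian matrix of the lift of $\alpha$ with respect to the $ne$ edges of the cover.

\begin{lem}\label{L-transfer}
In $T$, we have $\ell(A_W)=e\sum_{h \in W/F'}\ell(A)_h$.
\end{lem}
\begin{proof}
The matrix $A_W$ is obtained by applying a ring homomorphism $\iota$ to each entry of $A$. Here $\iota(g)$ is the matrix whose $(a,b)$-entry is $t_agt_b^{-1}$ if this element lies in $W$, and is $0$ otherwise. If $Z$ denotes the diagonal matrix with entries $1 \otimes \bar{t}_a$, then
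\[ D\iota(g)=\iota(g) \otimes \bar{g}+Z\iota(g)-\iota(g)Z. \]
The contributions of the last two terms to $\ell(A_W)$ cancel, by the invariance of the trace under conjugation. Thus $\ell(A_W)$ is the trace of $(\iota \otimes 1)(A^{-1}DA)$. Finally, the class of $\tr\,\iota(g)$ in $C$ is $eg$ if $g \in W$, and is $0$ otherwise.
\end{proof}

So $e\,\delta_W(\alpha)$ is the logarithmic trace computed on the cover, with its term of degree $0$ removed. For $q \geq 1$, we use the two subgroups
\[ W_{n,q}:=\langle F', x_1^q, x_2, \ldots, x_n \rangle, \hspace{2em} U_{n,q}:=\langle F', x_1^q, x_2^q, \ldots, x_n^q \rangle. \]
The first defines the cyclic cover considered in \cite{Sat}. The second is the intersection of the images of the first under $\Aut F$, and $U_{n,q}/F'=qH$ is preserved by all of $\Aut S$.

\begin{lem}\label{L-large}
For each $q \geq 1$, the set
\[ \mathcal{A}_q:=\{ \alpha \in \Aut S \,|\, \delta_{U_{n,q}}(\alpha)=0 \} \]
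is a subgroup of $\Aut S$. Any finite subset of $\Aut S$ is contained in $\mathcal{A}_q$ for all sufficiently large $q$.
\end{lem}
\begin{proof}
The set $\mathcal{A}_q$ is the zero set of a crossed homomorphism. Each $\delta(\alpha)$ has only finitely many non-zero components, and a non-zero element of $H$ lies in $qH$ for only finitely many $q$.
\end{proof}

\section{Non-vanishing of the traces}\label{S-Low}

It remains to show that every $\mathcal{A}_q$ is a proper subgroup. We first find non-zero elements of $C$, and then realize them by automorphisms.

\subsection{Class functions}

For $h \in H$, choose $g \in F$ with $\bar{g}=h$, and define
\[ \varepsilon_h : R \to C_h, \hspace{2em} s \mapsto (s-1)g. \]
Since the elements (\ref{eq-span}) vanish in $\Lambda$, this is a homomorphism which is trivial on $[R,F]$ and does not depend on $g$. Let $R_h$ be the subgroup of $R$ generated by $[R,F]$ and by all the commutators $[f,g]$ with
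\[ f,g \in F, \hspace{1em} \bar{g}=h, \hspace{1em} [f,g] \in R. \]
Then $R_h$ is normal in $F$, and $R/R_h$ is an abelian group on which $F$ acts trivially. We write it additively.

\begin{lem}\label{L-class}
The kernel of $\varepsilon_h$ is contained in $R_h$.
\end{lem}
\begin{proof}
The set $X:=\{ g \in F \,|\, \bar{g}=h \}$ is a union of cosets of $R$, and is closed under conjugation. For each conjugacy class $a$ of $F/R$ contained in the image of $X$, choose an element $g_a \in X$ mapping into $a$. Every $g \in X$ can be written as
\[ g=s \cdot fg_af^{-1}, \hspace{1em} s \in R, \,\,\, f \in F, \]
for a unique $a$. Define $\tau(g) \in R/R_h$ to be the class of $s$. If also $g=s_1 \cdot f_1g_af_1^{-1}$, then
\[ s_1^{-1}s=f\,[f^{-1}f_1,g_a]\,f^{-1}. \]
The commutator on the right therefore lies in $R$, and so in $R_h$. Hence $\tau$ is well defined. By construction,
\[ \tau(fgf^{-1})=\tau(g), \hspace{2em} \tau(sg)=s+\tau(g) \]
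for all $f \in F$, $s \in R$ and $g \in X$.

Extend $\tau$ linearly to the component of degree $h$ of $\Z[F]$. By the first identity, $\tau$ vanishes on the commutators of degree $h$. By the second, it vanishes on the elements (\ref{eq-span}) of degree $h$. Thus it induces a homomorphism $C_h \to R/R_h$, and $\tau \circ \varepsilon_h$ is the natural projection.
\end{proof}

Let $E:=\langle x_2,x_3 \rangle$. Since $F$ embeds in $E$ and $R \neq 1$ is fully invariant, we have $R \cap E \neq 1$. Let $m$ be the largest integer with $R \cap E \subset \gamma_m(E)$. Then $m \geq 2$, because $R \subset F'$.

For $y \in E$, let $\kappa_y : F \to E$ be the homomorphism which sends $x_1$ to $y$, fixes $x_2$ and $x_3$, and kills the other generators. Full invariance gives
\begin{equation}\label{eq-kappa}
 \kappa_y(R)=R \cap E \subset \gamma_m(E).
\end{equation}
Write $\kappa:=\kappa_1$. It induces a homomorphism
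\[ \Theta : R \to \gamma_m(E)/\gamma_{m+1}(E) \]
which is trivial on $[R,F]$. Its image is a non-zero free abelian group, and is equal to $\Theta(R \cap E)$. Hence we can fix a homomorphism $\theta : R \to \Z$ factoring through $\Theta$, and an element $r$, such that
\[ r \in R \cap E, \hspace{2em} \theta(r)=1. \]

\begin{lem}\label{L-theta}
For $j \geq 1$, the map $\Theta$ vanishes on $R_{j\bar{x}_1}$. Consequently, $\varepsilon_{j\bar{x}_1}(r)$ has infinite order in $C$.
\end{lem}
\begin{proof}
Suppose $\bar{g}=j\bar{x}_1$ and $[f,g] \in R$. We show $\Theta([f,g])=0$. Note that $\kappa(g) \in E'$. This settles the case $m=2$, so we assume $m \geq 3$.

Write $\bar{f}=\sum_i a_i\bar{x}_i$. By (\ref{eq-kappa}), the elements $\kappa_y(f)$ and $\kappa_y(g)$ commute modulo $\gamma_3(E)$, so their classes in $E/E'$ are linearly dependent. Taking $y=x_2$ and $y=x_3$, we obtain $a_3=0$ and $a_2=0$ respectively. Set
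\[ z:=f^jg^{-a_1}. \]
Then $\kappa_y(z) \in E'$ for every $y \in E$. Moreover $[z,g]=[f^j,g]$ lies in $R$, and is congruent to $[f,g]^j$ modulo $[R,F]$.

Let $y=x_2^t$ with $t \geq 1$, so that $\kappa_y(g) \in x_2^{jt}E'$. Suppose that $\kappa_y(z)$ lies in $\gamma_l(E)$ but not in $\gamma_{l+1}(E)$. Since $l \geq 2$, the bracket with $x_2$ is injective in degree $l$ of the free Lie ring. Hence $[\kappa_y(z),\kappa_y(g)]$ does not lie in $\gamma_{l+2}(E)$. By (\ref{eq-kappa}), this forces $l \geq m-1$. We have shown
\[ \kappa_{x_2^t}(z) \in \gamma_{m-1}(E) \hspace{1em} \text{for all $t \geq 1$.} \]

Now take any finite quotient of $E/\gamma_{m-1}(E)$, and let $t$ be its order. The maps $\kappa$ and $\kappa_{x_2^t}$ agree in this quotient, so the image of $\kappa(z)$ is trivial. By residual finiteness, $\kappa(z) \in \gamma_{m-1}(E)$. Since $\kappa(g) \in \gamma_2(E)$, we obtain $\kappa([z,g]) \in \gamma_{m+1}(E)$. Therefore
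\[ j\,\Theta([f,g])=\Theta([z,g])=0, \]
and the first assertion follows because the target of $\Theta$ is torsion-free. The second follows from Lemma \ref{L-class} and $\theta(r)=1$.
\end{proof}

\subsection{The automorphisms $\sigma_k$}

For $k \geq 1$, set $r_k:=x_1^{k+1}rx_1^{-(k+1)}$. Let $\sigma_k$ be the endomorphism of $S$ defined by
\[ x_i \mapsto \begin{cases}
     r_kx_1, \hspace{1em} & i=1, \\
     x_i, & i \neq 1.
   \end{cases} \]

\begin{lem}\label{L-auto}
The map $\sigma_k$ is an automorphism of $S$.
\end{lem}
\begin{proof}
Define $\sigma_k^-$ in the same way with $r_k^{-1}$ in place of $r_k$. Both endomorphisms fix $r$ and induce the identity on $F/R$. Hence both fix $r_k$ modulo $R'$. It follows that $\sigma_k\sigma_k^-$ and $\sigma_k^-\sigma_k$ induce the identity on $F/R'$. They therefore induce the identity on $F/R$ and on each $\gamma_l(R)/\gamma_{l+1}(R)$ with $l<c$. These groups are the factors of a finite normal series of $S$, so both compositions are bijective.
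\end{proof}

\begin{lem}\label{L-value}
We have
\[ \delta(\sigma_k)=-\sum_{j=1}^k \varepsilon_{j\bar{x}_1}(r) \otimes j\bar{x}_1. \]
\end{lem}
\begin{proof}
The matrix $J(\sigma_k)$ differs from the identity only in its first row. Since $\partial_1r=0$, its $(1,1)$-entry is
\[ \partial_1(r_kx_1)=(1-r_k)(1+x_1+\cdots+x_1^k)+r_k. \]
In $\Lambda$ we have $r_k=r$. So this entry is $1+b$, where
\[ b=-\sum_{j=1}^k (r-1)x_1^j. \]
As the matrix is triangular, $\delta(\sigma_k)$ is the class of $(1+b)^{-1}Db$. From $I(R)^2 \subset \fa$ we get $b^2=0$ and $b\,Db=0$. Hence $(1+b)^{-1}Db=Db$, which is the stated sum.
\end{proof}

We can now prove the main result.

\begin{thm}\label{T-main}
Let $n \geq 3$, and let $R \neq 1$ be a fully invariant subgroup of $F$ contained in $F'$. Assume that $c \geq 3$, or that $c=2$ and $R \subset F''$. Then $\Aut (F/\gamma_c(R))$ is not finitely generated.
\end{thm}
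\begin{proof}
Let $q \geq 1$. By Lemma \ref{L-value}, the component of $\delta(\sigma_q)$ of degree $q\bar{x}_1$ is $-q\,\varepsilon_{q\bar{x}_1}(r) \otimes \bar{x}_1$. This is non-zero by Lemma \ref{L-theta}. Thus $\sigma_q \notin \mathcal{A}_q$, and $\mathcal{A}_q$ is a proper subgroup. By Lemma \ref{L-large}, every finite subset of $\Aut S$ lies in one of these proper subgroups.
\end{proof}

\section{On abelian quotients in the free solvable case}\label{S-Ab}

In this section, we assume $n,d \geq 3$, and take $R=F^{(d-1)}$ and $c=2$. Then $S=S_{n,d}$, and we set $G:=F/R=S_{n,d-1}$. Our aim is to replace $T$ by a module which is finitely generated as an abelian group. Recall that free solvable groups are torsion-free, since their derived factors are free abelian.

The next lemma rests on Mal'cev's description \cite{Mal} of commuting elements in $G$. We include a proof of the part that we need.

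\begin{lem}\label{L-malcev}
For $h \neq 0$, the kernel of $\varepsilon_h$ is $[R,F]$.
\end{lem}
\begin{proof}
Suppose $\bar{g} \neq 0$ and $[f,g] \in R$, and let $A$ be the abelian subgroup of $G$ generated by $f$ and $g$. We show that $A$ is cyclic. Its preimage in the central extension $F/[R,F]$ is then abelian. This gives $R_h=[R,F]$, and Lemma \ref{L-class} applies.

Set $N:=F^{(d-2)}$ and $Q:=F/N$, and consider $\partial : G \to \Z[Q]^n$. Since $N \subset F'$, the element $g$ has infinite order in $Q$, so left multiplication by $g-1$ is injective on $\Z[Q]$. If $a \in A \cap (N/N')$, then $\partial(ga)=\partial(ag)$ gives $(g-1)\partial a=0$. Hence $\partial a=0$ and $a=1$. Thus $A$ embeds in $Q$, and is free abelian of rank one or two.

Suppose the rank is two. Since $\Z[Q]^n$ is a free $\Z[A]$-module, we have $H^1(A,\Z[Q]^n)=0$. So there is $v=(v_i) \in \Z[Q]^n$ with $\partial g=(g-1)v$. By (\ref{eq-fund}),
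\[ g-1=(g-1)\sum_i v_i(x_i-1). \]
Hence $\sum_i v_i(x_i-1)=1$, which is impossible because the left hand side has augmentation $0$.
\end{proof}

Wegner \cite{Weg} proved the Farrell--Jones conjecture for virtually solvable groups. We use its standard consequence: \emph{if $K$ is a torsion-free solvable group, then its Whitehead group is trivial, that is, $K_1(\Z[K])$ is generated by the units $\pm g$ with $g \in K$.}

\begin{lem}\label{L-wh}
Let $\alpha \in \Aut S$ and $h \neq 0$. Then $\delta(\alpha)_h \in \varepsilon_h(R) \otimes H$. If $\alpha$ lifts to an automorphism of $S_{n,d+1}$, then $\delta(\alpha)_h=0$.
\end{lem}
\begin{proof}
Let $K$ be $G$ or $S$. The ring $\Z[K]$ is graded by $H$. The map $\ell$ for this ring is a homomorphism to an abelian group, and is unchanged by stabilization of matrices. So it factors through $K_1(\Z[K])$. Since $\ell(\pm g)=1 \otimes \bar{g}$, all its values have degree $0$.

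Take $K=G$, and apply this to the reduction of $J(\alpha)$. We find that $\delta(\alpha)_h$ maps to $0$ in $T(\Z[G])$. The kernel of $C \to C(\Z[G])$ is the image of $I(R)$, whose component of degree $h$ is $\varepsilon_h(R)$. This proves the first assertion.

If $\alpha$ lifts to $S_{n,d+1}$, then the Jacobian matrix of the lift is defined over $\Z[S]$, and is invertible by (\ref{eq-chain}). It reduces to $J(\alpha)$. Taking $K=S$, we obtain the second assertion.
\end{proof}

With $m$ as in Section \ref{S-Low}, set
\[ P:=R/\big([R,F]\,(R \cap \gamma_{m+1}(F))\big), \hspace{2em} M:=P \otimes H. \]
The abelian group $P$ is a subquotient of $F/\gamma_{m+1}(F)$, so $M$ is finitely generated. The group $\Aut S$ acts on $P$, and diagonally on $M$. The map $\theta$ factors through $P$. Hence some homomorphism $M \to \Z$ takes the value $1$ on the element $\mu:=r \otimes \bar{x}_1$.

By Lemmas \ref{L-malcev} and \ref{L-wh}, for $h \neq 0$ we can regard $\delta(\alpha)_h$ as an element of $(R/[R,F]) \otimes H$. Let $\Delta_h(\alpha)$ be its image in $M$, and set
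\[ \Delta_W(\alpha):=\sum_{0 \neq h \in W/F'}\Delta_h(\alpha) \in M. \]
Since $\alpha(\varepsilon_h(s))=\varepsilon_{\alpha(h)}(\alpha(s))$, this is a crossed homomorphism on the stabilizer of $W/F'$. For $W=W_{n,q}$ or $W=U_{n,q}$, Lemma \ref{L-value} gives
\begin{equation}\label{eq-tri}
 \Delta_W(\sigma_k)=\begin{cases}
    0, & k<q, \\
    -q\mu, \hspace{1em} & k=q.
 \end{cases}
\end{equation}

\begin{thm}\label{T-ab}
Let $n \geq 3$ and $d \geq 3$.
\begin{enumerate}
\item The abelianization of $\IA(S_{n,d})$ has infinite rank.
\item For each prime $p$, some subgroup of finite index in $\Aut S_{n,d}$ maps onto an infinite direct sum of copies of $\Z/p\Z$.
\item The image of $\Aut S_{n,d+1}$ together with a finite set never generates $\Aut S_{n,d}$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) All the $\sigma_k$ lie in $\IA(S)$. By (\ref{eq-tri}), the crossed homomorphisms
\[ \Delta_{W_{n,q}} : \IA(S) \to M \otimes \Q, \hspace{1em} q \geq 1, \]
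are linearly independent.

On the other hand, the images of the groups $R \cap \gamma_l(F)$ form a finite filtration of $P$. The group $\IA(S)$ acts trivially on its factors, since an endomorphism of $F$ which is the identity on $H$ is the identity on each $\gamma_l(F)/\gamma_{l+1}(F)$. Thus $M \otimes \Q$ is a finite iterated extension of trivial $\IA(S)$-modules. The space of crossed homomorphisms is left exact in the module. If $\mathrm{Hom}(\IA(S),\Q)$ were finite dimensional, then so would be the space of crossed homomorphisms into $M \otimes \Q$. This is a contradiction.

(2) Let $\Gamma$ be the kernel of the action of $\Aut S$ on the finite group $M/pM$. The automorphism $\sigma_k$ multiplies $x_1$ by an element which is central in $F/[R,F]$. It therefore fixes the commutator subgroup of $F/[R,F]$ pointwise. As $R \subset F'$, we get $\sigma_k \in \Gamma$. By Lemma \ref{L-large}, the maps $\Delta_{U_{n,q}}$ define a homomorphism
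\[ \Gamma \to \bigoplus_{q \geq 1, \,\, p \nmid q} M/pM. \]
By (\ref{eq-tri}), the images of the $\sigma_k$ with $p \nmid k$ are linearly independent over $\Z/p\Z$. So the image is an infinite dimensional vector space over $\Z/p\Z$.

(3) By Lemma \ref{L-wh}, the image of $\Aut S_{n,d+1}$ lies in every $\mathcal{A}_q$. A given finite set lies in $\mathcal{A}_q$ for large $q$, and $\sigma_q \notin \mathcal{A}_q$.
\end{proof}

A subgroup of $\Aut S$ is called a congruence subgroup if it contains the kernel of $\Aut S \to \Aut (S/L)$ for some characteristic subgroup $L$ of finite index. The congruence subgroup property is the statement that all subgroups of finite index are of this form.

\begin{cor}\label{C-csp}
For $n,d \geq 3$, the group $\Aut S_{n,d}$ has uncountably many subgroups of finite index which are not congruence subgroups.
\end{cor}
\begin{proof}
Since $S$ is finitely generated, there are only countably many congruence subgroups. By Theorem \ref{T-ab} (2), there are uncountably many subgroups of finite index.
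\end{proof}

\section{The cases of small rank or derived length}\label{S-Cla}

Combining Theorem \ref{T-main} with earlier work, we obtain the complete answer for free solvable groups.

\begin{thm}\label{T-class}
Let $n,d \geq 1$. The group $\Aut S_{n,d}$ is finitely generated if and only if $n \leq 2$, or $d=1$, or $d=2$ and $n \geq 4$.
\end{thm}
\begin{proof}
If $n=1$ or $d=1$, the group is $\GL(n,\Z)$. If $n=2$, every IA-automorphism of $S_{2,d}$ is inner by \cite{BFM}. Then $\Aut S_{2,d}$ has a two-generator normal subgroup with quotient $\GL(2,\Z)$, and so is finitely generated. If $d=2$ and $n \geq 4$, it is a quotient of the finitely generated group $\Aut F$ by \cite{BM2}. If $(n,d)=(3,2)$, it is not finitely generated by \cite{BM1}.

In all other cases $n,d \geq 3$. Then $R=F^{(d-1)}$ is a non-trivial fully invariant subgroup contained in $F''$, and Theorem \ref{T-main} applies with $c=2$.
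\end{proof}

Theorem \ref{T-main} also covers most free polynilpotent groups. Given integers $c_1,\ldots,c_s \geq 2$, define $N_0:=F$ and $N_i:=\gamma_{c_i}(N_{i-1})$. Taking $R=N_{s-1}$, we obtain

\begin{cor}
Let $n \geq 3$. If $s \geq 3$, or if $s=2$ and $c_2 \geq 3$, then $\Aut (F/N_s)$ is not finitely generated.
\end{cor}

The free polynilpotent groups of rank at least three which are left out are the free nilpotent groups and the groups $F/\gamma_{c}(F)'$. Our argument makes no assertion about them.

\end{document}
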